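\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbf R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\RHom}{\bR\!\operatorname{Hom}}
\newcommand{\RcHom}{\bR\mathcal{H}om}
\newcommand{\Hom}{\operatorname{Hom}}
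\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\operatorname{op}}

\title[Categorical resolution over a regular base]
{Categorical resolution of singularities over a regular base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lunts proved that the bounded derived category of coherent sheaves on a
separated scheme of finite type over a perfect field is smooth. We find
the exact range of this theorem over an arbitrary field, and over any
excellent regular ring of finite dimension. For a scheme $X$ of finite
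type, $D(X)$ has a categorical resolution if and only if $X$ agrees to
first order with a smooth scheme at each of its points. The category
$D^b(\coh X)$ is smooth if and only if in addition $X$ is separated, and
then it is homotopically finitely presented.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A DG algebra over a commutative ring $R$ is called smooth when its
diagonal bimodule is perfect. Lunts \cite{Lu} defines a {\it categorical
resolution} of the derived category $D(X)$ of a scheme as a functor
$D(X)\to D(B)$ which is fully faithful on $\Perf(X)$, where $B$ is a
smooth DG algebra. His main theorem (\cite{Lu}, Theorem 6.3) concerns
separated schemes of finite type over a perfect field. It says that
$D^b(\coh X)$ is smooth, and so provides a canonical resolution of $D(X)$.

Over other bases the theorem holds for some singular schemes and fails for
some regular ones. In this paper we determine exactly when it holds. Let
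$R$ be an excellent regular ring of finite Krull dimension, for instance
any field, $\bbZ$ or $\bbZ_p$. Let $X$ be an $R$-scheme of finite type,
not necessarily flat, reduced or separated. We call $X$ {\it first-order
smooth} if near each of its points $x$ it can be cut out of a smooth
$R$-scheme by equations which lie in $\fm_x^2$. Our main result
(Theorem \ref{main}) consists of two assertions.

\medskip

a) {\it $D(X)$ has a categorical resolution over $R$ if and only if $X$ is
first-order smooth.}

b) {\it $D^b(\coh X)$ is smooth over $R$ if and only if $X$ is separated
and first-order smooth. In this case it is homotopically finitely
presented over $R$.}

\medskip

Over a perfect field every scheme is first-order smooth. Over an arbitrary
field $k$ the condition says that $\fm_x/\fm_x^2$ and the fiber of
$\Omega_{X/k}$ have the same dimension at each closed point $x$. Over
$\bbZ$ it says that every $\bbF_q$-point lifts to $W_2(\bbF_q)$. Thus the
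bounded derived category of finitely generated $\bbZ/p^2$-modules is
smooth over $\bbZ$, whereas $D(\bbZ/p)$ has no categorical resolution over
$\bbZ$ at all. Over an imperfect field a cuspidal curve can have a
categorical resolution while its normalization has none
(Example \ref{exfield}). For any separated $X$ of finite type over $\bbZ$,
the category $D^b(\coh X_{\cO_F})$ is smooth over the ring of integers
$\cO_F$ of a suitable quadratic field (Example \ref{exquad}).

Let us recall the earlier work. Lunts's theorem strengthens a result of
Rouquier \cite{Rou}. It was revisited in \cite{LuSch} and extended to
algebras finite over their center in \cite{ELS}. The proofs rest on a
K\"unneth formula for coherent complexes (see also \cite{Ga}). Over an
imperfect field this formula was known for schemes which have a
stratification by smooth subschemes \cite{EfPo}; in the same way
\cite{ELS} treats finite-dimensional algebras with separable semisimple
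quotient. Our examples show that these conditions are not necessary.
Relative K\"unneth formulas in other settings are studied in \cite{ArGa}
and \cite{ToVe}, and resolutions which are smooth and proper over a base
in \cite{Ku}.

In characteristic zero more is known. Kuznetsov and Lunts \cite{KuLu}
resolve proper schemes by smooth and proper categories. Efimov \cite{Ef}
shows that $D^b(\coh X)$ is a quotient of the derived category of a smooth
proper variety, and deduces Kontsevich's conjecture that it is
homotopically finitely presented. He asks whether the assumption on the
characteristic can be dropped. Resolution of singularities in positive
characteristic has recently been announced (see \cite{PeSch}, Remark 2),
and one may expect it to extend these arguments to perfect fields. Beyond
perfect fields the two statements part ways. Homotopy finiteness holds
whenever it is not ruled out by the failure of smoothness. On the other
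hand, over every imperfect field there is a first-order smooth finite
scheme for which no smooth proper variety as above exists
(Proposition \ref{proper}).

Our constructions use neither resolution of singularities nor alterations.
We deduce smoothness from a K\"unneth formula, as Lunts does. The new
point is that the strata need not be smooth. If $Z$ is a complete
intersection in a smooth scheme $Y$, then the direct image functor from
$Z$ to its first infinitesimal neighborhood is a direct summand of a
functor which factors through $Y$ (Lemma \ref{split}). For homotopy
finiteness we show that certain compactness properties of a complex
descend along filtered colimits of coefficient categories. Here we borrow
the Auslander algebra of a square-zero extension from \cite{KuLu} and
\cite{Ef}.

\section{DG categories, ind-coherent complexes, compact objects}

\subsection{Conventions}
Throughout, $R$ is an excellent regular ring of finite Krull dimension. A
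{\it scheme} is a scheme of finite type over $R$. DG categories and
functors are $R$-linear. We treat DG categories as stable
$\infty$-categories, and small ones are assumed Karoubian. A functor is
{\it continuous} if it preserves colimits.

Tensor products, direct and inverse images, limits and colimits are
derived, and $\otimes$ stands for $\otimes_R$. In particular $X\times T$
is the derived fiber product over $R$. It is the ordinary product when one
factor is flat. We write $D(X)$ for the derived category of quasi-coherent
sheaves and $D^b(X)$ for the subcategory of complexes with bounded {\it
coherent} cohomology. Since $R$ has finite global dimension, $a\boxtimes b$
lies in $D^b(X\times T)$ for $a\in D^b(X)$ and $b\in D^b(T)$.

The thick subcategory generated by a set $\cS$ of objects is denoted
$\thick(\cS)$. As in \cite{Lu}, $\langle\overline G\rangle_d$ consists of
the direct summands of $d$-fold extensions of arbitrary direct sums of
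shifts of $G$.

\subsection{Smoothness and homotopy finiteness}

\begin{defi}
A continuous functor between compactly generated DG categories has {\it
finite rank} if it lies in the thick subcategory generated by the functors
$\RHom(a,-)\otimes b$ with $a$ and $b$ compact. A compactly generated
category is {\it smooth} if its identity functor has finite rank. A small
category $\cB$ is {\it smooth} if $\Ind\cB$ is.
\end{defi}

If $\cT$ is smooth, then the sum of the finitely many objects $b$ involved
is a compact generator. So $\cT\simeq D(B)$ for a DG algebra $B$. The
endofunctors of finite rank of $D(B)$ are the perfect bimodules. Hence
this is the notion of smoothness used in \cite{Lu}.

\begin{defi}[\cite{Lu}, Definition 4.1 and Remark 4.2]
A {\it categorical resolution} of $D(X)$ is a continuous functor from
$D(X)$ to a smooth compactly generated category which is fully faithful on
$\Perf(X)$.
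\end{defi}

A small DG category is {\it homotopically finitely presented} (hfp) if it
is a compact object of the $\infty$-category of small DG categories. An
hfp category is smooth (\cite{ToVa}, 2.14).

Let $\cC$ be a small DG category. For a compactly generated $\cT$ put
$\cT_\cC=\cT\otimes\Ind\cC$. The compact objects of $\cT_\cC$ form the
category $\cT^c\otimes\cC$. A continuous functor $\Theta:\cT\to\cT'$
induces a functor $\cT_\cC\to\cT'_\cC$, which we again call $\Theta$. It
commutes with change of $\cC$, and it preserves compact objects if the
original functor does. Adjunctions between continuous functors persist as
well.

An object $M\in\cT_\cC$ is {\it pseudo-perfect} if $\RHom(a,M)\in\Ind\cC$
is compact for all $a\in\cT^c$. Directly from the definitions we have:
\begin{equation}\label{rank}
\text{if $\Theta$ has finite rank and $M$ is pseudo-perfect, then
$\Theta(M)$ is compact.}
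\end{equation}

\begin{lemma}\label{crit}
Let $\cB$ be a small smooth DG category. Assume that for every filtered
colimit $\cC=\colim\cC_\alpha$, each pseudo-perfect object of
$\cB\otimes\cC$ is the image of a pseudo-perfect object of some
$\cB\otimes\cC_\alpha$. Then $\cB$ is hfp.
\end{lemma}

\begin{proof}
We have $(\Ind\cB)_\cC=\Fun(\cB^{\op},\Ind\cC)$, and the pseudo-perfect
objects form the subcategory $\Fun(\cB^{\op},\cC)$. By \eqref{rank} with
$\Theta=\id$, this is a full subcategory of $\cB\otimes\cC$. The functor
$\cB\otimes(-)$ commutes with filtered colimits. Hence
$$\colim\Fun(\cB^{\op},\cC_\alpha)\to\Fun(\cB^{\op},\cC)$$
is fully faithful. It is essentially surjective by assumption. So
$\cB^{\op}$ is hfp, and therefore so is $\cB$.
\end{proof}

\subsection{Ind-coherent complexes}\label{indcoh}
Put $\cI(X)=\Ind D^b(X)$. By \cite{Kr} this is the homotopy category of
injectives $K(\Inj X)$. It contains the category $D^+(X)$ of bounded below
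quasi-coherent complexes as a full subcategory. The inclusion
$D^{\geq n}(X)\subset\cI(X)$ preserves filtered colimits, and each object
of $D^{\geq n}(X)$ is a filtered colimit of objects of
$D^b(X)\cap D^{\geq n}(X)$.

Suppose that an exact functor $\Phi:D^+(X)\to D^+(T)$ takes $D^{\geq0}$
into some $D^{\geq n}$ and commutes with filtered colimits in $D^{\geq0}$.
It follows that $\Phi$ extends uniquely to a continuous functor
$\cI(X)\to\cI(T)$. These extensions respect compositions, morphisms of
functors and exact triangles. This applies to $f_*$, to $u^!$ for a
locally closed embedding $u$, to $\RcHom(G,-)$ for $G\in D^b(X)$, and to
$(-)\otimes b:D^+(R)\to D^+(T)$ for $b\in D^b(T)$. Thus the usual formulas
relating these functors on $D^+$ hold on $\cI(X)$, and hence on
$\cI(X)_\cC$. We use them without further comment. The same applies to
modules over a noetherian $R$-algebra $\Lambda$, for which we write
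$\cI(\Lambda)$.

\subsection{Two lemmas on localization}

\begin{lemma}\label{local}
Let $X=U_1\cup\dots\cup U_n$ be an open covering and $M\in\cI(X)_\cC$. If
all $M|_{U_i}$ are compact (resp.\ zero), then so is $M$.
\end{lemma}

\begin{proof}
For a nonempty $S\subset\{1,\dots,n\}$ let $h_S$ be the embedding of
$\bigcap_{i\in S}U_i$. The identity functor is the finite limit of the
functors $h_{S*}h_S^*$. So $\RHom(M,-)$ is the finite limit of the
functors $\RHom(h_S^*M,h_S^*(-))$, which are continuous (resp.\ zero).
\end{proof}

For a closed subset $Z\subset X$ let $D^b_Z(X\times T)$ be the category of
complexes in $D^b(X\times T)$ which are supported over $Z$.

\begin{lemma}\label{verdier}
Let $U\subset X$ be open. Let $F$ be an object and $\cS$ a set of objects
of $D^b_Z(X\times T)$. If $F|_{U\times T}\in\thick(\cS|_{U\times T})$,
then $F\in\thick(\cS\cup D^b_{Z\setminus U}(X\times T))$.
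\end{lemma}

\begin{proof}
It suffices to know that $D^b_Z/D^b_{Z\setminus U}\to D^b(U\times T)$ is
fully faithful. We recall the standard argument. Let $h$ be the embedding
of $U\times T$ and let $F'\in D^b_Z$. The cone $N$ of $F'\to h_*h^*F'$ is
bounded, quasi-coherent and supported over $Z\setminus U$. We need that
every morphism from an object of $D^b$ to such a complex $N$ factors
through an object of $D^b_{Z\setminus U}$. This holds when $N$ is a
shifted sheaf, since a sheaf is the union of its coherent subsheaves. By
the octahedral axiom the property is stable under extensions in $N$.
\end{proof}

\section{First-order smooth schemes}

\begin{defi}
A scheme $X$ is {\it first-order smooth at} $x\in X$ if some open
neighborhood of $x$ has a closed embedding into a smooth $R$-scheme $Y$
whose ideal $I$ satisfies $I_x\subset\fm_{Y,x}^2$. It is {\it first-order
smooth} if this holds at every point.
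\end{defi}

The next lemma identifies this condition with the smallest case of the
infinitesimal criterion for smoothness. We write $\Omega_{Y/R}(x)$ for the
fiber of $\Omega_{Y/R}$ at $x$.

\begin{lemma}\label{fos}
Choose any closed embedding of a neighborhood of $x$ into a smooth scheme
$Y$, with ideal $I$. Let $(Q,\fm,K)$ be the local ring of $Y$ at $x$. The
following are equivalent.

a) $X$ is first-order smooth at $x$.

b) For every surjection of $R$-algebras $\tilde K\to K$, where $\tilde K$
is a local ring of length two, the point $\Spec K\to X$ extends to
$\Spec\tilde K$.

c) Every $g\in I_x$ such that $dg(x)=0$ in $\Omega_{Y/R}(x)$ lies in
$\fm^2$.
\end{lemma}

\begin{proof}
$a)\Rightarrow b)$. Take an embedding as in the definition and extend the
point to the smooth ambient scheme. The extension kills the square of the
maximal ideal, so it lands in $X$.

$b)\Rightarrow c)$. Suppose that $g\in I_x$, $dg(x)=0$ and $g\notin\fm^2$.
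The ring $Q$ is regular because $R$ is. Choose regular parameters
$g,t_2,\dots,t_n$ and put $\tilde K=Q/(g^2,t_2,\dots,t_n)$. By b) there is
an $R$-algebra map $\phi:Q\to\tilde K$ over $K$ which kills $I_x$. The
projection $Q\to\tilde K$ differs from $\phi$ by an $R$-derivation
$Q\to g\tilde K\simeq K$. This derivation does not kill $g$, which
contradicts $dg(x)=0$.

$c)\Rightarrow a)$. Choose $f_1,\dots,f_r\in I_x$ whose differentials form
a basis of the image of the $Q$-linear map $I_x\to\Omega_{Y/R}(x)$. Near
$x$ they cut out a smooth subscheme $Y'\subset Y$ containing $X$. By c) we
have $I_x\subset(f_1,\dots,f_r)+\fm^2$, so $Y'$ is as required.
\end{proof}

By b), a scheme is first-order smooth at all points of any smooth locally
closed subscheme. At a regular point of $X$ first-order smoothness is the
same as smoothness, because a regular local ring has no proper regular
quotient of the same embedding dimension.

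\begin{lemma}\label{test}
a) It suffices to check first-order smoothness at the points which are
closed in their fibers over $\Spec R$. If $R$ is a Jacobson ring, it
suffices to check it at the closed points.

b) Let $R=k$ be a field and $x$ a closed point. Then $X$ is first-order
smooth at $x$ if and only if
$\dim_{k(x)}\fm_x/\fm_x^2=\dim_{k(x)}\Omega_{X/k}(x)$.

c) Let $x$ lie over $s\in\Spec R$ and assume that $k(x)$ is separable over
$k(s)$. Then $X$ is first-order smooth at $x$ if and only if the map
$\fm_s/\fm_s^2\otimes_{k(s)}k(x)\to\fm_x/\fm_x^2$ is injective.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{fos}.

a) Let $g$ violate condition c) of that lemma at $x$. By excellence $g$
defines a regular Cartier divisor in a neighborhood of $x$ in $Y$. Also
$dg$ vanishes at every point of $\overline{\{x\}}$. So $g$ violates the
condition on a nonempty open subset of $\overline{\{x\}}$. This subset
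contains a point of the required kind.

b) After cutting $Y$ by $f_1,\dots,f_r$ as in the last proof, we may assume
that $dg(x)=0$ for all $g\in I_x$. Then
$\dim\Omega_{X/k}(x)=\dim_xY=\dim\fm/\fm^2$. Both conditions now say that
$I_x\subset\fm^2$.

c) Since $Y$ is smooth and $K$ is separable over $k(s)$, the sequence
$$0\to\fm_s/\fm_s^2\otimes_{k(s)}K\to\fm/\fm^2
\stackrel{d}{\to}\Omega_{Y/R}(x)$$
is exact. Both conditions say that the image of $I_x$ in $\fm/\fm^2$ meets
the kernel of $d$ trivially.
\end{proof}

In particular, every scheme over a perfect field is first-order smooth.

\section{Examples over imperfect fields and over the integers}

\begin{example}\label{exfield}
Let $R=k$ be a field of characteristic $p$, let $t\in k\setminus k^p$, and
put $z=x^p-t\in k[x]$. Then $dz=0$. By Lemma \ref{fos}c) the scheme
$\Spec k[x]/(z^m)$ is first-order smooth exactly when $m\geq2$.

For odd $p$ consider the plane curve $C_m$ given by $y^2=z^m$. It is smooth
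away from the point with maximal ideal $(y,z)$. Again it is first-order
smooth exactly when $m\geq 2$. None of these schemes has a stratification
by smooth subschemes. Note that $C_1$ is the normalization of $C_3$.
\end{example}

\begin{example}\label{exZ}
Let $R=\bbZ$. By Lemma \ref{test}, $X$ is first-order smooth if and only if
$p\notin\fm_x^2$ for each closed point $x$, where $p$ is the residue
characteristic. Equivalently, $X(W_2(\bbF_q))\to X(\bbF_q)$ is surjective
for all $q$. For instance $\Spec\bbZ/n$ is first-order smooth exactly when
$p^2$ divides $n$ for every prime divisor $p$ of $n$. The same holds for
the arithmetic surface $xy=n$.
\end{example}

\begin{example}\label{exquad}
Let $X$ be any scheme of finite type over $\bbZ$. Spread out a
stratification of its generic fiber. We find $N$ such that over
$\bbZ[1/N]$ the scheme $X$ is a union of smooth locally closed subschemes.
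Let $F$ be a quadratic field ramified at all primes dividing $N$. We claim
that $X_{\cO_F}$ is first-order smooth over $\cO_F$.

This is clear away from $N$. Let $x$ be a closed point over a prime $\fp$
dividing $N$. We have $\cO_F/\fp^2\simeq\bbF_p[\epsilon]/(\epsilon^2)$. So
there is a $k(x)[\epsilon]/(\epsilon^2)$-point of $X_{\cO_F}$ through $x$
which is constant on the factor $X$ and sends a uniformizer of $\fp$ to
$\epsilon$. Hence the uniformizer is not in $\fm_x^2$, and
Lemma \ref{test}c) applies.
\end{example}

\section{Categorical resolution for schemes over a regular ring}

\begin{theo}\label{main}
Let $R$ be an excellent regular ring of finite Krull dimension and let $X$
be a scheme of finite type over $R$.

a) The category $D(X)$ has a categorical resolution over $R$ if and only if
$X$ is first-order smooth. In this case there is a resolution which is
fully faithful on all of $D(X)$ and preserves compact objects.

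b) The following are equivalent:

\quad i) $D^b(\coh X)$ is smooth over $R$;

\quad ii) $D^b(\coh X)$ is homotopically finitely presented over $R$;

\quad iii) $X$ is separated and first-order smooth.
\end{theo}

We deduce the theorem from five propositions, which are proved in the
subsections below.

\begin{prop}\label{finrank}
Let $X$ be first-order smooth and let $j:X\to\overline X$ be an open
embedding into a separated scheme. Let $w:W\to\overline X$ be a locally
closed embedding and $G\in D^b(W)$. Then the functor
$$\RcHom(G,w^!j_*(-)):\cI(X)\to\cI(W)$$
has finite rank. In particular (take $W=\overline X=X$ and $G=\cO_X$), the
category $D^b(X)$ is smooth.
\end{prop}

\begin{prop}\label{hfp}
If $X$ is separated and first-order smooth, then $D^b(X)$ is hfp.
\end{prop}

\begin{prop}\label{necess}
If $D(X)$ has a categorical resolution, then $X$ is first-order smooth.
\end{prop}

\begin{prop}\label{sep}
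If $D^b(X)$ is smooth, then $X$ is separated.
\end{prop}

\begin{prop}\label{glue}
If $X$ is first-order smooth, then $\Perf(X)$ is a full subcategory of a
small smooth DG category.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
An embedding of $\Perf(X)$ into a small smooth category $\cB$ extends to a
fully faithful continuous functor $D(X)\to\Ind\cB$ which preserves compact
objects. So a) follows from Propositions \ref{necess} and \ref{glue}.

In b), the implication $iii)\Rightarrow ii)$ is Proposition \ref{hfp}, and
$ii)\Rightarrow i)$ holds for all DG categories. Assume i). Then the
inclusion $\Perf(X)\subset D^b(X)$ gives a categorical resolution
$D(X)\to\cI(X)$. Hence iii) follows from Propositions \ref{necess} and
\ref{sep}.
\end{proof}

Under the conditions of b), any classical generator $E$ of $D^b(X)$
identifies $\cI(X)$ with $D(A)$, where $A=\RHom(E,E)$. So the resolution is
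the canonical one of \cite{Lu}.

\subsection{Proof of Proposition \ref{finrank}}
The following lemma takes the place of smooth stratifications.

\begin{lemma}\label{split}
Let $Y$ be an affine scheme and $J\subset\cO(Y)$ an ideal generated by a
regular sequence $t_1,\dots,t_n$. Let $Z\subset Z_2\subset Y$ be defined by
$J$ and $J^2$. For a scheme $T$ consider the embeddings
$$i:Z\times T\to Y\times T,\qquad e:Z\times T\to Z_2\times T.$$
Then $e_*:D(Z\times T)\to D(Z_2\times T)$ is a direct summand of
$e_*i^*i_*$.
\end{lemma}

\begin{proof}
Put $P=\bbZ[t_1,\dots,t_n]$ and $P_m=P/(t_1,\dots,t_n)^m$. The sequence is
regular, so $Z\times T$ and $Z_2\times T$ are the derived base changes of
$Y\times T$ along $P\to P_1$ and $P\to P_2$. The functors $e_*$ and
$e_*i^*i_*$ are therefore base changes of two $P$-linear functors
$D(P_1)\to D(P_2)$. These are given by the DG modules $P_1$ and
$P_1\otimes_PP_1$ over $\Gamma=P_2\otimes_PP_1$. It suffices to show that
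the first module is a direct summand of the second in $D(\Gamma)$.

Use the Koszul resolution of $P_1$. Then $\Gamma$ is the exterior algebra
over $P_2$ on $\xi_1,\dots,\xi_n$, with $d\xi_a=t_a$. It has the
$\bbZ$-basis $\xi_S$, $t_a\xi_S$, where $S\subset\{1,\dots,n\}$. The module
$P_1\otimes_PP_1$ is the quotient $\Gamma/(t_1,\dots,t_n)$, whose
differential is zero.

Let $H\subset\Gamma$ be spanned by the elements $t_a\xi_S$ with
$S\neq\emptyset$ and $a\geq\min S$. Then $H^2=0$ and $dH=0$, so
$\Gamma_0=\bbZ\oplus H$ is a DG subring. For nonempty $S$ we have
$$d\xi_S\equiv t_{\min S}\,\xi_{S\setminus\{\min S\}}\pmod H.$$
Thus $d$ pairs off the basis elements of $\Gamma/\Gamma_0$, and
$\Gamma_0\to\Gamma$ is a quasi-isomorphism. Restriction of scalars is then
an equivalence $D(\Gamma)\simeq D(\Gamma_0)$. But $H$ acts by zero on
$\Gamma/(t_1,\dots,t_n)$. So over $\Gamma_0$ this module is the direct sum
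of $P_1=\bbZ$ and shifted copies of $\bbZ$.
\end{proof}

\begin{lemma}[K\"unneth formula]\label{kunneth}
Let $X$ be first-order smooth and let $T$ be any scheme. Then
$D^b(X\times T)$ is classically generated by the objects $a\boxtimes b$
with $a\in D^b(X)$ and $b\in D^b(T)$.
\end{lemma}

\begin{proof}
First let $Y$ be smooth and affine, and let $q:Y\times T\to T$ be the
projection. We claim that the objects $q^*b$ classically generate
$D^b(Y\times T)$. The structure sheaf of the diagonal of $Y$ lies in
$\thick(\cO_{Y\times Y})$. So a coherent sheaf $F$ on $Y\times T$ lies in
$\thick(q^*q_*F)$. The sheaf $q_*F$ is the union of its coherent
subsheaves. Hence $F$ belongs to the localizing subcategory of
$\cI(Y\times T)$ generated by the compact objects $q^*b$. Since $F$ is
compact, it belongs to the thick subcategory which they generate \cite{Ne}.

Now let $\cS\subset D^b(X\times T)$ be the thick subcategory generated by
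all $a\boxtimes b$. We prove that $D^b_Z(X\times T)\subset\cS$ by
noetherian induction on the reduced closed subscheme $Z\subset X$.

Let $x$ be a generic point of $Z$. Embed an affine neighborhood $U$ of $x$
into a smooth affine $Y$ so that the ideal $I$ of $U$ satisfies
$I_x\subset\fm_{Y,x}^2$. Let $J$ be the ideal of $Z\cap U$ in $Y$. Then
$J_x=\fm_{Y,x}$ is the maximal ideal of a regular local ring. After
shrinking $Y$ we may therefore assume that $J$ is generated by a regular
sequence and that $I\subset J^2$. So the first infinitesimal neighborhood
of $Z\cap U$ in $Y$ is contained in $U$. Denote by $i$ and $e$ the
embeddings of $(Z\cap U)\times T$ into $Y\times T$ and $U\times T$.

Let $F\in D^b((Z\cap U)\times T)$. By Lemma \ref{split}, $e_*F$ is a direct
summand of $e_*i^*i_*F$. Apply the first paragraph to $i_*F$. We find that
$e_*F$ lies in the thick subcategory generated by the objects
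$$e_*i^*q^*b=(\cO_Z\boxtimes b)|_{U\times T}.$$
The objects $e_*F$ classically generate $D^b_{Z\cap U}(U\times T)$, as one
sees by filtering cohomology sheaves by powers of $J$. Lemma \ref{verdier}
and the induction hypothesis for $Z\setminus U$ complete the proof.
\end{proof}

We now prove the proposition by the duality argument of \cite{Lu},
Proposition 6.17. Let $\omega$ be a dualizing complex on $X$ and put
$\bbD=\RcHom(-,\omega)$. Let $p,q$ be the projections of $X\times W$. For
$\cK\in D^b(X\times W)$ define
$$\Phi_\cK:D^b(X)\to D^+(W),\qquad \Phi_\cK(F)=q_*\RcHom(p^*\bbD F,\cK),$$
and extend it to a continuous functor $\cI(X)\to\cI(W)$. The assignment
$\cK\mapsto\Phi_\cK$ is exact. We have natural isomorphisms
$$\Phi_{a\boxtimes b}(F)\simeq\RHom(\bbD F,a)\otimes b
\simeq\RHom(\bbD a,F)\otimes b.$$
To check the first one, reduce by Mayer--Vietoris to affine $X$ and $W$.
Then resolve $\bbD F$ by finite free modules. Since $R$ has finite global
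dimension, only finitely many terms of the resolution contribute to a given
degree on either side. By Lemma \ref{kunneth} we conclude that every
$\Phi_\cK$ has finite rank.

Put $V=W\cap X$, with its embeddings $u:V\to X$ and $v:V\to W$. Since
$\overline X$ is separated, $\gamma=(u,v):V\to X\times W$ is a closed
embedding. The complex $u^!\omega$ is dualizing, so
$H=\RcHom(v^*G,u^!\omega)$ lies in $D^b(V)$. Hence
$\gamma_*H\in D^b(X\times W)$, and
\begin{align*}
\Phi_{\gamma_*H}(F)&\simeq v_*\RcHom(u^*\bbD F,H)
\simeq v_*\RcHom(v^*G,u^!\bbD\bbD F)\\
&\simeq\RcHom(G,v_*u^!F)\simeq\RcHom(G,w^!j_*F).
\end{align*}
This proves Proposition \ref{finrank}.

\subsection{Proof of Proposition \ref{hfp}}
We verify the hypothesis of Lemma \ref{crit}. Fix a colimit
$\cC=\colim\cC_\alpha$ over a directed set. The word {\it eventually} means
``for all sufficiently large $\alpha$''.

For any scheme $W$ we have $D^b(W)\otimes\cC=\colim D^b(W)\otimes\cC_\alpha$.
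So a compact $M\in\cI(W)_\cC$ comes from a compatible system of compact
objects $M_\alpha\in\cI(W)_{\cC_\alpha}$, defined eventually. Morphisms and
isomorphisms between compact objects descend in the same way. In
particular, if $M=0$, then eventually $M_\alpha=0$. The difficulty is that
the functors $i^!$ and $\RcHom(G,-)$ do not preserve compact objects.

\begin{lemma}\label{auslander}
Let $i:Z\to W$ be a closed embedding of affine schemes whose ideal $I$
satisfies $I^2=0$. Assume that $M\in\cI(W)_\cC$ and $N=i^!M$ are compact,
and that $N'_\alpha:=\RcHom_Z(I,N_\alpha)$ is eventually compact. Then
eventually $i^!M_\alpha\simeq N_\alpha$.
\end{lemma}

\begin{proof}
Write $W=\Spec A$ and $Z=\Spec A_0$. Consider the Auslander algebra
$$\Lambda=\left(\begin{array}{cc}A&A_0\\ I&A_0\end{array}\right).$$
A left $\Lambda$-module is a pair $(F,F_0)$, where $F$ is an $A$-module and
$F_0$ is an $A_0$-module, with an $A$-linear map $u:F_0\to F$ and an
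$A$-bilinear map $v:I\times F\to F_0$ such that $uv(r,f)=rf$ and
$v(r,uf_0)=0$. We have the $A$-linear exact functors
$$\pi(F,F_0)=F,\qquad\rho(F,F_0)=F_0,$$
and, for an $A_0$-module $L$,
$$\sigma L=(L,L),\qquad\tau L=(L,0),\qquad\iota L=(0,L),$$
where $u=\id$ and $v=0$ in $\sigma L$. They preserve finitely generated
modules. The functor $\sigma$ is left adjoint to $\rho$, and
$\rho\sigma=\id$, $\rho\tau=0$, $\pi\iota=0$. We mark derived right and
left adjoints by superscripts $r$ and $l$. Subsection \ref{indcoh} applies
to the five functors and to $\pi^r$ and $\iota^r$. We need three facts.

\medskip

1) {\it We have $\pi\pi^r=\id$ and $\rho\pi^r=i^!$, and there is an exact
triangle}
$$\sigma\, i^!(-)\to\pi^r(-)\to\tau\,\RcHom_Z(I,i^!(-)).$$

Indeed, let $J$ be an injective $A$-module. Then $J_0=\Hom_A(A_0,J)$ is an
injective $A_0$-module and $\pi^rJ=(J,J_0)$. Moreover
$J/J_0=\Hom_A(I,J)=\Hom_{A_0}(I,J_0)$. Apply this termwise to complexes of
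injectives.

\medskip

2) {\it We have $\iota^r\sigma\simeq\RcHom_Z(I,-)[-2]$ and
$\iota^r\tau\simeq[-1]$.}

Let $P=(A,I)$ be the projective module which corepresents $\pi$. There is
an exact sequence
$$0\to\sigma I\to P\to\sigma A_0\to\iota A_0\to0.$$
The functors $\sigma$ and $\tau$ preserve products, so they have left
adjoints on the unbounded derived categories. By adjunction
$\sigma^l\sigma=\id$, $\tau^l\sigma=0$ and $\sigma^lP=\tau^lP=A_0$. Also
$\sigma^l$ takes $P\to\sigma A_0$ to an isomorphism. Hence
$$\sigma^l\iota A_0\simeq I[2],\qquad\tau^l\iota A_0\simeq A_0[1].$$
The functors $\sigma^l\iota$ and $\tau^l\iota$ are continuous and
$A$-linear. So they are given by these two complexes, regarded as DG modules
over $A_0\otimes_AA_0$. Each complex has a single cohomology module, and
$H^0(A_0\otimes_AA_0)=A_0$. Therefore the bimodule structures are the
obvious ones. Passing to right adjoints gives 2).

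\medskip

3) {\it If $L\in\cI(\Lambda)_{\cC_\alpha}$ and $\iota^rL=0$, then
$L\to\pi^r\pi L$ is an isomorphism.}

Let $\Sigma$ be the cone of $\id\to\pi^r\pi$. It takes $D^b(\Lambda)$ to
bounded below complexes whose cohomology is killed by $\pi$, and so lies in
the image of $\iota$. Such a complex is the colimit of its truncations. It
therefore belongs to the localizing subcategory of $\cI(\Lambda)$ generated
by $\iota D^b(Z)$. Consequently $\Sigma L$ belongs to the localizing
subcategory generated by $\iota(\cI(Z)_{\cC_\alpha})$. On the other hand
$\iota^r\pi^r=0$, so $\iota^r\Sigma L=0$. Thus $\Sigma L$ is right
orthogonal to that subcategory, and $\Sigma L=0$.

\medskip

By 1), $\pi^rM$ is the cone of a morphism $\tau N'[-1]\to\sigma N$, where
$N'=\RcHom_Z(I,N)$ is the image of $N'_\alpha$. This is a morphism of
compact objects, so it descends. We obtain compact objects $L_\alpha$ with
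image $\pi^rM$, and exact triangles
$$\sigma N_\alpha\to L_\alpha\to\tau N'_\alpha.$$
The object $\pi L_\alpha$ is compact with image $M$. So eventually
$\pi L_\alpha\simeq M_\alpha$.

By 2), $\iota^rL_\alpha$ is an extension of $N'_\alpha[-1]$ by
$N'_\alpha[-2]$, so it is compact. Its image over $\cC$ is
$\iota^r\pi^rM=0$. Hence eventually $\iota^rL_\alpha=0$, and then
$L_\alpha\simeq\pi^rM_\alpha$ by 3). Applying $\rho$ gives
$N_\alpha\simeq i^!M_\alpha$.
\end{proof}

Call $M\in\cI(W)_\cC$ {\it tame} if $\RcHom(G,i^!M)\in\cI(Z)_\cC$ is compact
for every closed embedding $i:Z\to W$ and every $G\in D^b(Z)$. A tame
object $M$ is compact, and all the objects $i^!M$ are tame.

\begin{lemma}\label{affine}
Let $W$ be affine, let $M\in\cI(W)_\cC$ be tame, and let $G\in D^b(W)$. Then
$\RcHom(G,M_\alpha)$ is eventually compact.
\end{lemma}

\begin{proof}
By noetherian induction we may assume the lemma for all closed subschemes
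$Z\neq W$. The objects $G$ for which the conclusion holds form a thick
subcategory $\cS$, which contains $\cO_W$.

Let $i:Z\to W$ be a closed embedding with $Z\neq W$. If $i^!M_\alpha$ is
eventually compact, then $i_*D^b(Z)\subset\cS$. This follows from the
formula
$$\RcHom(i_*G',M_\alpha)=i_*\RcHom(G',i^!M_\alpha)$$
and the induction hypothesis for the tame object $i^!M$.

Suppose that $W$ is not reduced. Let $Z$ be defined by a nonzero ideal $I$
with $I^2=0$. The induction hypothesis, applied to $i^!M$ and
$I\in D^b(Z)$, verifies the assumption of Lemma \ref{auslander}. So
$i^!M_\alpha$ is eventually compact. Since $i_*D^b(Z)$ classically
generates $D^b(W)$, we are done.

Suppose that $W$ is reduced and nonempty. Its total ring of fractions is a
product of fields. So there is a nonzerodivisor $f$ such that $G$ is perfect
outside $Z=\{f=0\}$. By Lemma \ref{verdier}, $G$ lies in the thick
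subcategory generated by $\cO_W$ and $i_*D^b(Z)$. Since $Z$ is a Cartier
divisor, $i^!$ takes $D^b(W)$ to $D^b(Z)$. Hence $i^!M_\alpha$ is compact,
and $G\in\cS$.
\end{proof}

Now let $X$ be separated and first-order smooth. By Proposition
\ref{finrank} the category $D^b(X)$ is smooth, so it has a classical
generator $E$. By Nagata's theorem there is an open embedding
$j:X\to\overline X$ into a proper $R$-scheme. The scheme $\overline X$ need
not be first-order smooth. Extend $E$ to $\overline E\in D^b(\overline X)$,
and fix a finite covering of $\overline X$ by affine open subsets $W$.

Let $M\in\cI(X)_\cC$ be pseudo-perfect and put $\overline M=j_*M$. By
Proposition \ref{finrank} and \eqref{rank}, the object $\overline M$ is
compact and each $\overline M|_W$ is tame. Choose compact objects
$\overline M_\alpha$ with image $\overline M$. By Lemmas \ref{affine} and
\ref{local}, $\RcHom(\overline E,\overline M_\alpha)$ is eventually compact.

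We claim that eventually $\overline M_\alpha\to j_*j^*\overline M_\alpha$ is
an isomorphism. This can be checked on each $W$. Let $f=(f_1,\dots,f_r)$ be
equations of $W\setminus X$ and let $\Kos(f)$ be their Koszul complex. The
object $\RcHom(\Kos(f),\overline M_\alpha|_W)$ is compact, and its image
over $\cC$ is zero because $\overline M=j_*M$. So it eventually vanishes.
Each complex $\Kos(f_1^n,\dots,f_r^n)$ lies in $\thick(\Kos(f))$. Hence for
the same $\alpha$ the local cohomology
$$\colim_n\RcHom(\Kos(f_1^n,\dots,f_r^n),\overline M_\alpha|_W)$$
vanishes. This proves the claim.

Thus eventually
$$\RHom(E,j^*\overline M_\alpha)\simeq\RHom(\overline E,\overline M_\alpha)
\simeq\bR\Gamma(\overline X,\RcHom(\overline E,\overline M_\alpha)).$$
Since $\overline X$ is proper and $R$ is regular, $\bR\Gamma$ takes
$D^b(\overline X)$ to $\Perf(R)$. So the right hand side is eventually
compact. Therefore $j^*\overline M_\alpha$ is a pseudo-perfect object with
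image $M$. Proposition \ref{hfp} now follows from Lemma \ref{crit}.

\subsection{Proof of Proposition \ref{necess}}
We use three known facts.

\begin{itemize}
\item If a ring $\cO$ has finite global dimension, then
$D(\cO)=\langle\overline\cO\rangle_d$ for some $d$ (\cite{Ch}, Section 8).
\item Let $\Gamma$ be a DG ring. A composition of $d$ morphisms in
$D(\Gamma)$, each zero on cohomology, vanishes if its source lies in
$\langle\overline\Gamma\rangle_d$ (the ghost lemma, \cite{Ch}).
\item If $R'$ is an excellent ring of finite dimension, then
$D(R')=\langle\overline G\rangle_d$ for some $G\in D^b(R')$ and some $d$.
This is Aoki's theorem, in the form in which it is proved in \cite{Ao}.
\end{itemize}

Let $\theta:D(X)\to D(B)$ be a categorical resolution. By
Lemma \ref{test}a) it suffices to consider a point $x$ which is closed in
its fiber over a prime $\fp\subset R$. Put $K=k(x)$. We regard $K$ as a
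module over $\cO_{X,x}\otimes K$ by multiplication.

\begin{lemma}\label{induced}
There is $M\in D(\cO_{X,x})$ such that $K\in\thick(M\otimes K)$ in
$D(\cO_{X,x}\otimes K)$.
\end{lemma}

\begin{proof}
The field $K$ is finite over $k(\fp)$. Choose a finite $R$-subalgebra
$R'\subset K$ with $R'_\fp=K$, and choose $G\in D^b(R')$ as in Aoki's
theorem. (If $R$ is Jacobson we may take $x$ closed and $R'=G=K$, so that
this theorem is not needed.) Let $F$ be the $\cO_X$-submodule generated by
$R'$ in the direct image of $K$ under $\Spec K\to X$. This is a coherent
sheaf with an action of $R'$, and $F_x=K$.

Since $D(X)=\Ind\Perf(X)$, the formula
$$\RHom(P,\Psi(N))=\RHom(N,\theta(P^\vee)),\qquad P\in\Perf(X),$$
defines a functor $\Psi:D(B)^{\op}\to D(X)$. The map
$\RHom(F',P^\vee)\to\RHom(\theta F',\theta P^\vee)$ is an isomorphism for
perfect $F'$. By continuity of $\theta$ it is an isomorphism for all $F'$.
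Hence $\Psi\theta\simeq\RcHom(-,\cO_X)$.

Now work in the categories of objects with an action of $R'$. Since $B$ is
smooth, $\theta F$ lies in $\thick(B\otimes\RHom(B,\theta F))$, where $R'$
acts on the second factor. That factor belongs to
$\langle\overline G\rangle_d$. So $\theta F\in\thick(L\otimes G)$, where
$L$ is a direct sum of shifts of $B$. The complex $G$ is perfect over $R$.
Therefore $\Psi(L\otimes G)\simeq\Psi(L)\otimes G^*$, where
$G^*=\RHom_R(G,R)\in D^b(R')$. We obtain
$$\RcHom(F,\cO_X)\in\thick(\Psi(L)\otimes G^*).$$

Take stalks at $x$ and put $M=\Psi(L)_x$. We have
$\cO_{X,x}\otimes R'=\cO_{X,x}\otimes K$, and $G^*_\fp$ is a finite sum of
shifts of $K$. So $\thick(M\otimes K)$ contains
$\RHom_{\cO_{X,x}}(K,\cO_{X,x})$. Computed with an injective resolution of
$\cO_{X,x}$, this is a complex of $K$-vector spaces on which both
$\cO_{X,x}$ and $R'$ act through $K$. Its cohomology is nonzero in the
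degree equal to the depth of $\cO_{X,x}$. Hence a shift of $K$ is a direct
summand of it.
\end{proof}

Assume that $X$ is not first-order smooth at $x$. In the notation of
Lemma \ref{fos} there is $g\in I_x$ with $dg(x)=0$ and $g\notin\fm^2$. Then
$\cO=Q/(g)$ is a regular local ring which surjects onto $\cO_{X,x}$. Put
$\Gamma=\cO\otimes K$. The complex $M$ of Lemma \ref{induced} lies in some
$\langle\overline\cO\rangle_d$. Hence $K\in\langle\overline\Gamma\rangle_m$
for some $m$.

It follows that $K$ is perfect over $\Gamma$. Indeed, put $K_0=K$. The total
cohomology of $K_i$ is finitely generated over the noetherian ring
$H^0(\Gamma)$. So we can define $K_{i+1}$ as the cone of a map from a finite
sum of shifts of $\Gamma$ to $K_i$ which is surjective on cohomology. By the
ghost lemma $K\to K_m$ is zero. Hence $K$ is a direct summand of the fiber
of this map, which is perfect.

We now show that $K$ is not perfect, using Tate's resolution \cite{Ta}. The
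ring $Q_K=Q\otimes K$ is a localization of a smooth $K$-algebra, and
$\Gamma$ is the Koszul algebra $Q_K\langle\xi\rangle$ with $d\xi=g$.
Localize at the kernel $\fn$ of $Q_K\to K$. We have
$\fn/\fn^2=\Omega_{Y/R}(x)$, so $g\in\fn^2$. Write $g=\sum a_iy_i$, where
$y_1,\dots,y_n$ are regular parameters at $\fn$ and $a_i\in\fn$. Adjoin to
$\Gamma_\fn$ exterior variables $\xi_i$ of degree $-1$ and a divided power
variable $\eta$ of degree $-2$, with
$$d\xi_i=y_i,\qquad d\eta=\xi-\sum a_i\xi_i.$$
The substitution $\xi'=\xi-\sum a_i\xi_i$ shows that the result is
quasi-isomorphic to the Koszul complex of the $y_i$. So it is a semifree
resolution of $K$ over $\Gamma_\fn$. After applying
$(-)\otimes_{\Gamma_\fn}K$ its differential vanishes. Thus
$K\otimes_\Gamma K$ has unbounded cohomology. This contradiction proves
Proposition \ref{necess}.

\subsection{Proofs of Propositions \ref{sep} and \ref{glue}}

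\begin{proof}[Proof of Proposition \ref{sep}]
Let $h:U\to X$ and $U'\subset X$ be affine open subsets, and let $\Spec C$
be their ordinary product over $R$. For a continuous endofunctor $\Theta$ of
$\cI(X)$ consider $\bR\Gamma(U',\Theta(h_*\cO_U))$ as a module over
$\cO(U)\otimes\cO(U')$. For $\Theta=\RHom(a,-)\otimes b$ we get
$$\RHom(a|_U,\cO_U)\otimes\bR\Gamma(U',b),$$
whose cohomology modules are finitely generated over $C$. The identity
functor has finite rank, so the same is true of $\bR\Gamma(U\cap U',\cO)$.

This means that $\delta_*\cO_{U\cap U'}$ has bounded coherent cohomology,
where $\delta:U\cap U'\to\Spec C$ is the diagonal immersion. By the
projection formula its derived fibers vanish outside the image of $\delta$.
By Nakayama's lemma its support is equal to that image. So the image is
closed, and $X$ is separated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
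This is a gluing in the spirit of \cite{Lu}, Proposition 3.11. Choose an
affine open covering $X=U_1\cup\dots\cup U_n$. For nonempty
$S\subset\{1,\dots,n\}$ the scheme $U_S=\bigcap_{i\in S}U_i$ is separated.
So $\cI(U_S)$ is smooth by Proposition \ref{finrank}.

Let $\cT$ be the lax limit of these categories. Its objects are the families
$F_S\in\cI(U_S)$ with a homotopy coherent system of morphisms
$F_S|_{U_{S'}}\to F_{S'}$ for $S\subset S'$. These morphisms need not be
invertible. The evaluation functor $e_S:\cT\to\cI(U_S)$ is continuous. It has
a left adjoint $l_S$, where $(l_SF)_{S'}$ equals $F|_{U_{S'}}$ if
$S'\supset S$ and is zero otherwise. So $\cT$ is generated by the compact
objects $l_Sa$ with $a\in D^b(U_S)$.

Let $z_SF$ be the family with $F$ in place $S$ and zero elsewhere. Filtering
by the cardinality of $S$ shows that $\id_\cT$ is a finite extension of the
functors $z_Se_S$. Apply this to $l_Sb$. Descending induction on $S$ then
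shows that $z_Sb$ is compact for $b\in D^b(U_S)$. Since $\cI(U_S)$ is smooth,
$z_Se_S$ lies in the thick subcategory generated by the functors
$$z_S(\RHom(a,e_S(-))\otimes b)=\RHom(l_Sa,-)\otimes z_Sb.$$
Hence $\cT$ is smooth.

For $P\in\Perf(X)$ the family $(P|_{U_S})$ is a finite extension of the
compact objects $z_S(P|_{U_S})$. The resulting functor $\Perf(X)\to\cT^c$ is
fully faithful by Zariski descent.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Concluding remarks: excellence and properness}

\begin{remark}
Excellence entered only through Lemmas \ref{test}a) and \ref{induced}.
Suppose that the resolution $\theta$ preserves compact objects. Then it has
a continuous right adjoint $\theta^r$ with $\theta^r\theta=\id$. So the
identity of $D(X)$ lies in the thick subcategory generated by
$\RHom(B,\theta(-))\otimes\theta^rB$. Evaluating on the direct image of
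$k(x)$ gives Lemma \ref{induced} at every point $x$. Hence
Theorem \ref{main}b) holds over every regular ring of finite dimension. So
does Theorem \ref{main}a), if resolutions are required to preserve compact
objects.
\end{remark}

In view of \cite{KuLu} and \cite{Ef}, one might hope that a proper
first-order smooth scheme always has a smooth {\it and proper} categorical
resolution, and even one coming from a variety. This is false, already for
schemes which are finite and flat over the base.

\begin{prop}\label{proper}
In each of the following cases $X$ is first-order smooth, but $\Perf(X)$ is
not a full subcategory of $\cT$, and $D^b(X)$ is not a localization of $\cT$
(even up to direct summands).

a) $R=k$ is a field of characteristic $p$, and $X=\Spec k[x]/(x^p-t)^m$,
where $t\in k\setminus k^p$ and $m\geq2$ is prime to $p$. Here $\cT=D^b(Y)$
for any smooth proper $k$-scheme $Y$.

b) $R=\bbC[t]$ and $X=\Spec R[s]/(s^2-t^3)$. Here $\cT$ is any smooth and
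proper DG category over $R$.
\end{prop}

\begin{proof}
First-order smoothness follows from Example \ref{exfield} and
Lemma \ref{test}c).

Suppose that $q:\cT\to D^b(X)$ is a localization up to direct summands. The
functor $\RHom(\cO_X,q(-))$ takes values in $\Perf(R)$. Since $\cT$ is
smooth, it is corepresented by an object $E\in\cT$. This object is left
orthogonal to the kernel of $q$, so $\RHom(E,-)=\RHom(qE,q(-))$. It follows
that $qE\simeq\cO_X$ and $\RHom(E,E)\simeq\cO(X)$. An embedding of
$\Perf(X)$ also provides an object $E$ with these endomorphisms. We show
that no such object exists.

a) Let $L=k[x]/(x^p-t)$ and let $f:Y_L\to Y$ be the projection. The algebra
$\cO(X)$ acts on the cohomology sheaves of $E$. Filter them by the powers of
$x^p-t$. The quotients are coherent sheaves on $Y_L$, so $[E]=f_*v$ for some
$v\in K_0(Y_L)$. The ring $L\otimes_kL$ is local of length $p$ with residue
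field $L$. Hence $f^*f_*v=pv$, and
$$pm=\chi_Y(E,E)=p\,\chi_{Y_L}(f^*f_*v,v)=p^2\chi_{Y_L}(v,v),$$
where the Euler form of $Y_L$ is taken over $L$. This is impossible because
$m$ is prime to $p$.

b) We use the Gauss--Manin connection (\cite{Ge}, \cite{PVV}). The relative
periodic cyclic homology $H=HP_0(\cT/R)$ is a finitely generated $R$-module
with a connection, functorial in $\cT$ and compatible with \'etale base
change. In particular Chern characters of objects are horizontal.

Put $R'=\bbC[t^{\pm1/2}]$. Then $\cO(X)\otimes R'=R'\times R'$, and the
involution $t^{1/2}\mapsto-t^{1/2}$ exchanges the factors. Hence
$E\otimes R'=E_+\oplus E_-$, where the involution exchanges the summands and
$$\RHom(E_+,E_+)=R',\qquad\RHom(E_+,E_-)=0.$$
The element $c=\operatorname{ch}E_+-\operatorname{ch}E_-$ of $H\otimes R'$
is horizontal and anti-invariant. It is nonzero, since the functor
$\RHom(E_+,-)$ sends it to $1\in R'$. But $H\otimes\bbC[[t]]$ has a
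horizontal basis. So all horizontal elements of
$H\otimes\bbC((t^{1/2}))$ are invariant, which is a contradiction.
\end{proof}

The proof of a) uses coherent sheaves on $Y$. We have not been able to
extend it to arbitrary smooth and proper categories.

\medskip

\noindent{\bf Question.} Let $X$ be a proper first-order smooth scheme over
an imperfect field $k$. Is $\Perf(X)$ a full subcategory of some smooth and
proper DG category over $k$?

\begin{thebibliography}{PeSch}

\bibitem[Ao]{Ao} K.~Aoki, Quasiexcellence implies strong generation,
J. Reine Angew. Math. 780 (2021).

\bibitem[ArGa]{ArGa} D.~Arinkin, D.~Gaitsgory, Singular support of coherent
sheaves and the geometric Langlands conjecture, Selecta Math. 21 (2015);
arXiv:1201.6343.

\bibitem[Ch]{Ch} J.~D.~Christensen, Ideals in triangulated categories:
phantoms, ghosts and skeleta, Adv. Math. 136 (1998).

\bibitem[Ef]{Ef} A.~I.~Efimov, Homotopy finiteness of some DG categories
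from algebraic geometry, J. Eur. Math. Soc. 22 (2020); arXiv:1308.0135.

\bibitem[EfPo]{EfPo} A.~I.~Efimov, L.~Positselski, Coherent analogues of
matrix factorizations and relative singularity categories, Algebra Number
Theory 9 (2015); arXiv:1102.0261.

\bibitem[ELS]{ELS} A.~Elagin, V.~A.~Lunts, O.~M.~Schn\"urer, Smoothness of
derived categories of algebras, arXiv:1810.07626.

\bibitem[Ga]{Ga} D.~Gaitsgory, Ind-coherent sheaves, Mosc. Math. J. 13
(2013).

\bibitem[Ge]{Ge} E.~Getzler, Cartan homotopy formulas and the Gauss--Manin
connection in cyclic homology, Israel Math. Conf. Proc. 7 (1993).

\bibitem[Kr]{Kr} H.~Krause, The stable derived category of a noetherian
scheme, Compos. Math. 141 (2005).

\bibitem[Ku]{Ku} A.~Kuznetsov, Simultaneous categorical resolutions,
arXiv:2101.06943.

\bibitem[KuLu]{KuLu} A.~Kuznetsov, V.~A.~Lunts, Categorical resolutions of
irrational singularities, Int. Math. Res. Not. (2015).

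\bibitem[Lu]{Lu} V.~A.~Lunts, Categorical resolution of singularities,
J. Algebra 323 (2010).

\bibitem[LuSch]{LuSch} V.~A.~Lunts, O.~M.~Schn\"urer, New enhancements of
derived categories of coherent sheaves and applications, J. Algebra 446
(2016); arXiv:1406.7559.

\bibitem[Ne]{Ne} A.~Neeman, The connection between the $K$-theory
localization theorem of Thomason, Trobaugh and Yao and the smashing
subcategories of Bousfield and Ravenel, Ann. Sci. \'Ecole Norm. Sup. 25
(1992).

\bibitem[PeSch]{PeSch} A.~Perry, S.~Schreieder, Resolution of singularities
in large characteristic, in: Report on the first Jane Street Math+AI
Workshop, arXiv:2612.50916.

\bibitem[PVV]{PVV} A.~Petrov, D.~Vaintrob, V.~Vologodsky, The Gauss--Manin
connection on the periodic cyclic homology, Selecta Math. 24 (2018);
arXiv:1711.02802.

\bibitem[Rou]{Rou} R.~Rouquier, Dimensions of triangulated categories,
J. K-Theory 1 (2008).

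\bibitem[Ta]{Ta} J.~Tate, Homology of Noetherian rings and local rings,
Illinois J. Math. 1 (1957).

\bibitem[ToVa]{ToVa} B.~To\"en, M.~Vaqui\'e, Moduli of objects in
dg-categories, Ann. Sci. \'Ecole Norm. Sup. 40 (2007); arXiv:math/0503269.

\bibitem[ToVe]{ToVe} B.~To\"en, G.~Vezzosi, Trace and K\"unneth formulas for
singularity categories and applications, arXiv:1710.05902.

\end{thebibliography}

\end{document}
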